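\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\title{The ranks of the unstable homotopy groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\length}{length}

\begin{document}

\begin{abstract}
We prove that for every prime $p$ and every $d\geq2$ the $p$-ranks of the groups $\pi_j(S^d)$ are unbounded, and that on average they grow at least logarithmically. The classes are constructed by iterating, in families, the inverse norm map which describes the James-Hopf map under the Bousfield-Kuhn functor.
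\end{abstract}

\maketitle

\section{Introduction}

Our subject is the size of the homotopy groups of one fixed sphere $S^d$, seen through the chromatic filtration. Height zero contributes at most two infinite cyclic groups. The $v_1$-periodic groups were determined by Mahowald \cite{ma82} and Thompson \cite{th90}, and their ranks are bounded. So height two is the first place to look for groups of large rank.

Serre \cite{se53} showed that infinitely many of the groups $\pi_j(S^d)$ are nonzero for $d\geq2$, and $\pi_j(S^2)$ is in fact nonzero for all $j\geq2$ by \cite{imw}. Exponential lower bounds hold for spaces such as Moore spaces and wedges of spheres \cite{hw,bo22}. For a single sphere, Burklund and Senger \cite[Appendix A]{bu22} proved the upper bound $\exp(O((\log j)^3))$ for the $p$-rank. As far as we know, there was no pair $(p,d)$ for which these $p$-ranks were known to be unbounded.

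More is known stably. For $p\geq5$, Oka \cite{oka} found stable stems of arbitrarily large rank using the elements $\beta_{k/j}$ with $j$ large; see \cite[Section 1.3]{bu22}. These elements cannot be expected to come from a fixed sphere, since by Wang \cite{wa14} the monochromatic stable Hopf invariant of $\beta_{k/j}$ lies in filtration $pj+1$. After disproving the telescope conjecture, Burklund, Hahn, Levy and Schlank announced in \cite[Section 1.5]{bhls} further results with Carmeli and Yanovski: every telescope of height at least two has an infinitely generated homotopy group, and the total rank of a suitable fixed number of consecutive stable stems tends to infinity. This is the closest work to ours.

We will solve the unstable problem for all $p$ and $d$, with a logarithmic lower bound. The construction shares an ingredient with \cite{wa14}. There the Bousfield-Kuhn functor of the James-Hopf map is expressed by the inverse of a norm map. Its effect on Morava $E$-theory is shown to be a trace, and the skeleton which carries the image of a class turns out to depend linearly on the denominators of that class. We will apply the same inverse norm fiberwise, prove a linear relation between skeleta and denominators at the level of telescopic homotopy, and iterate.

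\subsection{Background and notation}

\subsubsection{Telescopes and denominators}\label{tel}

Fix a prime $p$ and a height $n\geq2$. Spectra are $p$-local. We write $\one$ for the $T(n)$-local sphere, and smash products of $T(n)$-local spectra are understood to be localized. Let $E$ be Morava $E$-theory of height $n$, and put $E_*Q=\pi_*L_{K(n)}(E\wedge Q)$.

If $W$ is a finite spectrum of type $n$, then $L_{T(n)}W$ is the telescope of a $v_n$-self map \cite{hs98}, and its ordinary smash product with any spectrum is $T(n)$-local. The compact $T(n)$-local spectra are the retracts of such telescopes. They include $W\wedge Q$ for every dualizable $T(n)$-local spectrum $Q$. For such $Q$, the module $E^*Q$ is finitely generated \cite[Theorem 8.6]{hs99}, and $E_*Q=0$ implies $Q=0$ by the nilpotence theorem; see \cite[Sections 4.4 and 5.1]{csy1}.

Given $W$ of type $n$, let $V=W\wedge DW$ be its endomorphism ring, and choose $b\geq0$ so that $V$ is $(-b)$-connective. Let $v\in\pi_*V$ be a $v_n$-self map of $W$. By the asymptotic uniqueness of self maps \cite{hs98}, after passing to a power of $v$, left and right multiplication by $v$ are homotopic on $V$. Put
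$$V_M=\Sigma^{-M|v|}V,\qquad T=\varinjlim\,(V_0\xrightarrow{v}V_1\xrightarrow{v}\cdots)=L_{T(n)}V.$$
The products $V_M\wedge V_{M'}\rightarrow V_{M+M'}$ are then compatible up to homotopy with the product of $T$. Every image of the unit of $V_0$ will be called $1$.

\begin{defi}
Let $H$ be a functor from spectra to abelian groups. An element of $H(T)$ has denominator at most $M$ if it lies in the image of $H(V_M)$.
\end{defi}

\subsubsection{The Bousfield-Kuhn functor and the Goodwillie tower}\label{bk}

The Bousfield-Kuhn functor $\Phi_n$ takes pointed spaces to $T(n)$-local spectra; see \cite{ku08}. It preserves fiber sequences, and is insensitive to $p$-localization and to connected covers. Let $U$ be a finite complex of type $n$ with $p$-power torsion reduced homology, suspended enough to have a $v_n$-self map $\Sigma^tU\rightarrow U$. Then $\Phi_nX\wedge DU$ is the spectrum associated to the prespectrum which has $\Map_*(U,X)$ in the places $0,t,2t,\dots$. Its homotopy groups are the periodic homotopy groups $v_n^{-1}\pi_*(X;U)$.

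Let $A=(\Z/p)^k$, and let $\sigma_A$ be the reduced real permutation representation of $A\rtimes GL(A)$ on the set $A$. Let $L(k)_d$ be the summand of $\Sigma^\infty(S^{d\sigma_A})_{hA}$ cut out by the Steinberg idempotent of $GL(A)$. We use the following theorem of Arone and Mahowald \cite{am99} and Arone and Dwyer \cite{ad01}; see also \cite{ku08,br20}. For odd $d\geq1$, the Goodwillie tower gives a finite filtration of $\Sigma^{-d}\Phi_nS^d$ with layers
$$\Sigma^{-k}L_{T(n)}L(k)_d,\qquad 0\leq k\leq n.$$
The double suspension respects these filtrations, and on the layers it is induced by the inclusions $S^{d\sigma_A}\subset S^{(d+2)\sigma_A}$.

\subsubsection{Norm maps}\label{nm}

For a map of spaces $f:Z\rightarrow Y$, let $f_!$ and $f_*$ be the left and right adjoints of the pullback of local systems. We use the same letter for a spectrum and for the constant local system it defines, and we write $\Gamma(Y;-)$ for the spectrum of sections.

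If the fibers of $f$ are $\pi$-finite, there is a natural norm equivalence $\Nm:f_!\rightarrow f_*$ on $T(n)$-local systems. This is due to Kuhn \cite{ku04} for classifying spaces of finite groups, and to Carmeli, Schlank and Yanovski \cite[Theorem A]{csy1} in general. Norms are compatible with base change and with composition \cite[Section 4.2]{hl13}. When the fibers are $B\Z/p$, the norm map is defined for local systems of arbitrary spectra, and its cofiber is the fiberwise Tate construction.

\begin{defi}
Let $[f]$ be the composite
$$\one\rightarrow f_*\one\xrightarrow{\Nm^{-1}}f_!\one$$
of maps of local systems on $Y$. The cardinality $|f|\in\pi_0\one^Y$ is the composite of $[f]$ with the counit $f_!\one\rightarrow\one$.
\end{defi}

For $f:B\Sigma_p\rightarrow *$, the map $[f]$ is the telescopic form of the map used in \cite{wa14} to compute the James-Hopf map. Both $[f]$ and $|f|$ commute with base change, and $[gf]=g_![f]\circ[g]$. The map $f_*\one\simeq f_!\one\rightarrow\one$ gives an integration $\int_f:\one^Z\rightarrow\one^Y$, with $\int_ff^*x=|f|\,x$.

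Put $\one[Y]=L_{T(n)}\Sigma^\infty Y_+$. If $Y$ is $\pi$-finite, this spectrum is dualizable \cite{csy1}, and the norm is an equivalence $\one[Y]\simeq\one^Y$. For a map $f$ of $\pi$-finite spaces, the compatibility with composition shows that these equivalences identify $\one[f]$ with $\int_f$. All of this is equivariant for any group acting on the spaces, as one sees by working over the classifying space of the group.

\subsubsection{Cyclotomic extensions}\label{cyc}

Let $q=p$ for odd $p$, and $q=4$ for $p=2$. Put $B_k=K(\Z/qp^k,n)$. The inclusions of cyclic groups give homomorphisms $B_0\rightarrow B_1\rightarrow\cdots$.

In \cite{csy3} a direct factor $R_k$ of the commutative ring $\one[B_k]$ is constructed, called the cyclotomic extension of order $qp^k$. It is cut out by an invariant idempotent which comes from $\one[K(\Z/p,n)]$, so that $R_k=R_0\wedge_{\one[B_0]}\one[B_k]$. It is proved there that $R_k$ is a faithful $(\Z/qp^k)^\times$-Galois extension of $\one$. The module $E_*R_k$ is finite, free and even by \cite{rw80,hl13}. Hence $\Lambda_k=E_0R_k$ is a $(\Z/qp^k)^\times$-Galois extension of $E_0$ in the algebraic sense.

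We need the following form of the disproof of the telescope conjecture \cite[Sections 1.1 and 6]{bhls}. For $n\geq2$, the extension $R_\infty=\varinjlim R_k$ is not faithful. That is, there is a nonzero $T(n)$-local spectrum $Q$ with $Q\wedge R_\infty=0$.

\subsubsection{Other conventions}

For an abelian group $G$ we put $\rk_pG=\dim_{\mathbb{F}_p}G/pG$. Postnikov truncations are written $\tau_{\geq w}$, $\tau_{[w,w']}$ and so on. We will often use that $\Gamma(Y;-)$ lowers connectivity by at most $\dim Y$. Gaussian binomial coefficients are written $\binom{n}{k}_p$.

\subsection{Statement of the main results}

\begin{thm}\label{main}
Let $p$ be any prime, and let $X=S^d$ with $d\geq2$. There are constants $c>0$ and $\ell$, depending on $p$ and $X$, such that for all large $N$
$$\sum_{j=N}^{N+\ell}\rk_p\pi_j(X)\geq c\log N.$$
The same holds for $X=G/H$, where $H\subset G$ are compact connected Lie groups without exceptional simple factors and $H$ has fewer roots than $G$.
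\end{thm}

In particular the $p$-ranks of the homotopy groups of $S^2$ are unbounded at every prime. The second statement covers the classical simple Lie groups and the complex Grassmannians, for example. For general spaces we have:

\begin{thm}\label{fin}
Let $X$ be a simply connected finite complex with $\tilde H_*(X;\mathbb{Q})\neq0$. For all but finitely many primes $p$ there is a $c>0$ such that for all large $N$
$$\sum_{j\leq N}\rk_p\pi_j(X)\geq cN\log N.$$
In particular, for every simply connected closed manifold of positive dimension, the minimal number of generators of $\pi_j$ is unbounded.
\end{thm}

These two theorems only use height two. Without the rate of growth, the argument works at all higher heights.

\begin{thm}\label{per}
Let $X$ be as in Theorem \ref{main}, and let $n\geq2$. For every finite complex $U$ of type $n$, the group $v_n^{-1}\pi_j(X;U)$ is infinite for some $j$. Moreover $\Phi_nX$ is not $K(n)$-local.
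\end{thm}

\subsection{Outline of the proof}

Let $\rho$ be a fibration with fiber $B\Z/p$ over a complex of dimension $m$. We will show that the denominator of $[\rho]$ is at most linear in $m$. A class with denominator $M$ is in turn carried by a skeleton of dimension linear in $M$. So the cardinality of a tower of $k$ such fibrations has denominator at most exponential in $k$.

Next we find one finite complex $Y$ and fibrations $f_k$ over it, with fibers $K(\Z/qp^k,n-1)$, whose cardinalities generate an infinite subgroup of $T^0(Y)$. On $E$-homology the inverse norm gives a trace, and with this we show that a relation among the $|f_k|$ would make $R_\infty$ faithful. The principle that the failure of faithfulness produces infinitely many classes is due to the six authors of the announcement in \cite{bhls}. We know of no written account of their argument, which may overlap with this step. At height two, $f_k$ is a tower of about $k$ fibrations with fiber $B\Z/p$, so there are about $\log M$ of these classes with denominator at most $M$.

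It remains to move the classes to $S^d$. The spectrum $\Phi_nS^d$ is dualizable, and we prove that it is nonzero by computing an Euler characteristic from the roots of the $p$-series. Then $W$ can be chosen so that $T^0(Y)$ is a periodic homotopy group of $S^d$. By the Freudenthal theorem, a class with denominator $M$ is realized on $S^d$ in degrees linear in $M$.

\subsection{Organization of the paper}

Section \ref{fam} bounds the denominators of the inverse norm. Section \ref{ind} constructs the fibrations $f_k$ and proves the independence of their cardinalities. Section \ref{eul} computes the Euler characteristic. Section \ref{act} puts these together and proves the three theorems.

\section{The behavior of the inverse norm in families}\label{fam}

In this section $W$ is any finite spectrum of type $n$, and $V$, $v$, $T$ are as in Section \ref{tel}. We keep the names $[f]$ and $|f|$ for the images of these classes under $\one\rightarrow T$. We start with a single fiber.

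\begin{lem}\label{pt}
After replacing $v$ by a power, there is an $r\geq0$ such that for all $M\geq0$ and all $w$ the map
$$(\tau_{[w,w+r]}V_M)^{t\Z/p}\rightarrow(\tau_{[w-r,w]}V_{M+1})^{t\Z/p}$$
induced by $V_M\rightarrow V_{M+1}$ is null.
\end{lem}
\begin{proof}
The class $\Nm^{-1}(1)\in\pi_0T_{h\Z/p}$ lifts to some $\xi\in\pi_0(V_M)_{h\Z/p}$. After increasing $M$, the image of $\Nm(\xi)$ in $\pi_0V_M$ is $1$. Replacing $v$ by $v^M$, we may assume $M=1$. Since $\pi_0(\tau_{\leq0}V_1)^{h\Z/p}=\pi_0V_1$, the class $1$ in this group is a norm. So it vanishes in $\pi_0(\tau_{\leq0}V_1)^{t\Z/p}$.

Let $r=b+|v|$, so that $\tau_{\leq0}V_1=\tau_{[-r,0]}V_1$. The product induces a pairing
$$\tau_{[-r,0]}V_1\wedge\tau_{[w,w+r]}V_M\rightarrow\tau_{[w-r,w]}V_{M+1}.$$
Pairing with $1\in\pi_0V_1$, which is the element $v$, gives the map induced by $V_M\rightarrow V_{M+1}$. The Tate construction is lax monoidal, so the map in the lemma is multiplication by a class which is zero.
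\end{proof}

We fix this $v$ and $r$, and put $P=2r+1$. Let $\rho:Z\rightarrow Y$ be a fibration with fibers $B\Z/p$, where $Y$ is a CW complex of dimension at most $m$. For a spectrum $Q$, let $Q^t$ be the cofiber of $\Nm:\rho_!Q\rightarrow\rho_*Q$. This is a local system on $Y$ with fibers $Q^{t\Z/p}$, and it is exact in $Q$. Put
$$\cT_M^w=(\tau_{\geq w}V_M)^t.$$
In the next proof we give the $j$-cells of $Y$ the weight $Pj$. This lets one multiplication by $v$ improve a class over all the cells at once.

\begin{lem}\label{wt}
For every $M\geq0$, the class $1\in\pi_0\Gamma(Y;V_M^t)$ lifts to $\pi_0\Gamma(Y;\cT_M^{M-Pm})$.
\end{lem}
\begin{proof}
Let $Y_j$ be the $j$-skeleton. For a sequence $\cF_0\rightarrow\dots\rightarrow\cF_m$ of local systems on $Y$, let $\Gamma(\cF_\bullet)$ be the limit of
$$\Gamma(Y_0;\cF_0)\rightarrow\Gamma(Y_0;\cF_1)\leftarrow\Gamma(Y_1;\cF_1)\rightarrow\Gamma(Y_1;\cF_2)\leftarrow\cdots\leftarrow\Gamma(Y_m;\cF_m).$$
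This is exact in $\cF_\bullet$, and there are natural maps $\Gamma(Y;\cF_0)\rightarrow\Gamma(\cF_\bullet)\rightarrow\Gamma(Y;\cF_m)$. A factorization of every $\cF_j\rightarrow\cF_{j+1}$ through zero gives a splitting
\begin{equation}\label{split}
\Gamma(\cF_\bullet)\simeq\prod_j\Gamma(Y_j,Y_{j-1};\cF_j),
\end{equation}
which is natural for maps respecting the factorizations.

Let $G_M^w$ be this construction applied to the sequence $j\mapsto\cT_M^{w-Pj}$. We claim that the map
\begin{equation}\label{null}
G_M^w/G_M^{w+r+1}\rightarrow G_{M+1}^{w-r}/G_{M+1}^{w+1}
\end{equation}
is null. Write $a=w-Pj-r$. The two sides are $\Gamma(\cF_\bullet)$ and $\Gamma(\cF'_\bullet)$, and the steps from $j$ to $j+1$ are the rows of the diagram
$$\begin{array}{ccccc}
\cF_j=\cT_M^{a+r}/\cT_M^{a+2r+1}&\rightarrow&\cT_M^a/\cT_M^a&\rightarrow&\cT_M^{a-r-1}/\cT_M^{a}=\cF_{j+1}\\
\downarrow&&\downarrow&&\downarrow\\
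\cF'_j=\cT_{M+1}^{a}/\cT_{M+1}^{a+r+1}&\rightarrow&\cT_{M+1}^a/\cT_{M+1}^a&\rightarrow&\cT_{M+1}^{a-2r-1}/\cT_{M+1}^{a-r}=\cF'_{j+1}.
\end{array}$$
This diagram commutes coherently, because $\cT_M^x/\cT_M^y$ is a functor on a poset of triples $(M,x,y)$. The middle column is zero. By (\ref{split}), the map (\ref{null}) is therefore a product, over the cells of $Y$, of desuspensions of the maps $\cF_j\rightarrow\cF'_j$ on single fibers. These are null by Lemma \ref{pt}, which proves the claim.

The class $1\in\pi_0\Gamma(Y;\cT_0^0)$ gives an element $y_0\in\pi_0G_0^0$. Given $y_M\in\pi_0G_M^M$, the claim shows that its image in $\pi_0G_{M+1}^{M-r}$ lifts to some $y_{M+1}\in\pi_0G_{M+1}^{M+1}$. By induction $y_M$ maps to $1\in\pi_0\Gamma(Y;V_M^t)$. Its image under $G_M^M\rightarrow\Gamma(Y;\cT_M^{M-Pm})$ is the required lift.
\end{proof}

\begin{cor}\label{app}
Let $s>m$ and $M=s+Pm$. There is a class $\xi\in\pi_0\Gamma(Y;\rho_!V_M)$ such that $1-\Nm(\xi)\in V_M^0(Z)$ lifts to $(\tau_{\geq s}V_M)^0(Z)$.
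\end{cor}
\begin{proof}
By the lemma, $1$ vanishes in $\pi_0\Gamma(Y;(\tau_{<s}V_M)^t)$. So $1\in(\tau_{<s}V_M)^0(Z)$ is the norm of a class in $\pi_0\Gamma(Y;\rho_!\tau_{<s}V_M)$. The obstruction to lifting this class to $\rho_!V_M$ lies in $\pi_{-1}\Gamma(Y;\rho_!\tau_{\geq s}V_M)$, which is zero. Let $\xi$ be any lift.
\end{proof}

For $s$ large enough, this approximate inverse becomes exact in the telescope.

\begin{thm}\label{lin}
There is an integer $\lambda$, depending only on $V$ and $v$, such that $[\rho]\in\pi_0\Gamma(Y;\rho_!T)$ has denominator at most $\lambda(m+1)$.
\end{thm}
\begin{proof}
Apply Corollary \ref{app} with $s=m+1$ to get $M$ and $\xi$. The class $\Nm(\xi)$ restricts to $1$ at every point of $Z$, so it is a unit in $T^0(Z)$.

Apply the corollary again with $s'=M|v|+b+m+1$ to get $M'=s'+Pm$ and $\xi'$. Let $\epsilon$ be a lift of $1-\Nm(\xi')$, viewed as a map $\mathbb{S}\rightarrow\tau_{\geq s'}V_{M'}$ of local systems on $Z$. It induces a map $V_M\rightarrow V_M\wedge\tau_{\geq s'}V_{M'}$ of local systems on $Z$, which sends $\xi$ into
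$$\pi_0\Gamma(Y;\rho_!(V_M\wedge\tau_{\geq s'}V_{M'})).$$
This group is zero, since the coefficients are $(m+1)$-connective. By naturality of the norm we get $\Nm(\xi)\,(1-\Nm(\xi'))=0$ in $T^0(Z)$. Hence $\Nm(\xi')=1$ in $T^0(Z)$, which says that $\xi'$ lifts $[\rho]$. Finally $M'$ is a linear function of $m$.
\end{proof}

\begin{cor}\label{tow}
Let $Y$ be a finite complex. There is an integer $\mu\geq2$ with the following property. If $f:Z_k\rightarrow\dots\rightarrow Z_0=Y$ is a composite of $k$ fibrations with fibers $B\Z/p$, then $|f|\in T^0(Y)$ has denominator at most $\mu^k$.
\end{cor}
\begin{proof}
Write $g:Z_s\rightarrow Y$ and $\rho:Z_{s+1}\rightarrow Z_s$. Suppose that $[g]$ lifts to $x\in\pi_0\Gamma(Y;g_!V_M)$. Put $m=M|v|+b+\dim Y$. Let $g'$ be the restriction of $g$ to the $m$-skeleton of a CW model of $Z_s$, and let $\rho'$ be the pullback of $\rho$ to this skeleton. The cofiber of $g'_!V_M\rightarrow g_!V_M$ is $(\dim Y+1)$-connective, so $x$ lifts to $x'\in\pi_0\Gamma(Y;g'_!V_M)$.

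By Theorem \ref{lin}, $[\rho']$ lifts to a map $\mathbb{S}\rightarrow\rho'_!V_{M'}$ with $M'=\lambda(m+1)$. Multiplying by $V_M$ gives a map $V_M\rightarrow\rho'_!V_{M+M'}$ which covers $T\wedge[\rho']$. By base change, the image of $x'$ under
$$g'_!V_M\rightarrow g'_!\rho'_!V_{M+M'}\rightarrow g_!\rho_!V_{M+M'}$$
lifts $g_![\rho]\circ[g]=[g\rho]$.

There is a $\mu$, independent of $M$, with $M+M'+1\leq\mu(M+1)$. Starting from $M=0$ for $s=0$, we find that $[f]$ has denominator at most $\mu^k$. So does its image $|f|$.
\end{proof}

\section{Independence of the cardinalities}\label{ind}

We keep $W$, $V$ and $T$, and use the notation of Section \ref{cyc}. Let a generator $\gamma$ of $\Z$ act on $B_k$ through multiplication by $1+q$. This action is trivial on $B_0$. The extension $\Lambda_0\rightarrow\Lambda_k$ is Galois, with cyclic group of order $p^k$ generated by $\gamma$.

For $i\leq k$, let $\iota:B_i\rightarrow B_k$ be the standard map, and let $\iota^!$ be the composite
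$$\one[B_k]\xrightarrow{\Nm}\one^{B_k}\xrightarrow{\iota^*}\one^{B_i}\xrightarrow{\Nm^{-1}}\one[B_i].$$
The map $\iota$ is equivariant for the group $B_i\rtimes\Z$, where $B_i$ acts by translation. So $\iota^!$ is a map of $\one[B_i]$-modules in spectra with $\Z$-action. By base change along $\one[B_0]\rightarrow R_0$ we get $\Z$-equivariant maps of $R_i$-modules
$$\tr_{k,i}:R_k\rightarrow R_i,$$
and these are transitive: $\tr_{k,i}\tr_{j,k}=\tr_{j,i}$. The next lemma is the analogue of the trace formula of \cite{wa14}.

\begin{lem}\label{trace}
On $E$-homology, $\tr_{k,i}$ induces the trace $\Tr:\Lambda_k\rightarrow\Lambda_i$.
\end{lem}
\begin{proof}
We may assume $i=k-1$. The induced map is $\Lambda_i$-linear and commutes with $\gamma$, so it factors through the coinvariants of the Galois group of $\Lambda_k$ over $\Lambda_i$. The trace identifies these coinvariants with $\Lambda_i$. Hence the map is $a\Tr$ for some $a\in\Lambda_i$.

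The fiber of $\iota$ is $F=K(\Z/p,n-1)$. Let $o:*\rightarrow B_k$ be the base point. The norm takes $1\in\pi_0\one[B_k]$ to $|o|$, and
$$\int_\iota\iota^*|o|=|\iota|\,|o|=\int_oo^*|\iota|=|F|\,|o|.$$
So the image of $\iota^!(1)$ in $\pi_0\one[B_k]$ is $|F|$. In $E_0$ we have $|K(\Z/p,j)|=p^{\binom{n-1}{j}}$ by \cite[Section 2.2]{csy2}, so $|F|=p$. As $\Lambda_i\rightarrow\Lambda_k$ is injective, this gives $ap=a\Tr(1)=p$. Since $\Lambda_i$ is torsion free, $a=1$.
\end{proof}

Put $C_k=R_k^{h\Z}$. This is a commutative ring, and it is dualizable because it is the fiber of $\gamma-1$ on $R_k$. We get $C_i$-linear maps $\tr_{k,i}:C_k\rightarrow C_i$. Since $\Z$ acts trivially on $R_0$, there are ring maps $R_0\rightarrow C_0\rightarrow C_1\rightarrow\cdots$. Let $\bar C_k$ be the cofiber of $R_0\rightarrow C_k$.

\begin{lem}\label{ess}
There is an $i$ such that $V\wedge\bar C_i\rightarrow V\wedge\bar C_k$ is essential for all $k\geq i$.
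\end{lem}
\begin{proof}
Otherwise $\varinjlim V\wedge\bar C_k=0$, and $R_0\rightarrow R_\infty^{h\Z}$ is a $T(n)$-equivalence. Then $Q\wedge R_\infty=0$ implies $Q\wedge R_0=0$, and so $Q=0$ because $R_0$ is faithful. This contradicts the theorem of \cite{bhls} quoted in Section \ref{cyc}.
\end{proof}

We fix such an $i$. For $k\geq i$, let $\delta_k$ be the image of $\tr_{k,i}(1)$ in $\pi_0(V\wedge C_i)$.

\begin{lem}\label{indep}
The class $\delta_k$ is not an integral linear combination of the $\delta_j$ with $j>k$.
\end{lem}
\begin{proof}
Suppose that $\delta_k=\sum_{j>k}a_j\delta_j$, and put
$$u=1-\sum_{j>k}a_j\tr_{j,k}(1)\in\pi_0C_k.$$
Then $\tr_{k,i}(u)$ maps to zero in the ring $\pi_0(V\wedge C_i)$. Consider the composite
$$\psi:C_k\xrightarrow{u}C_k\xrightarrow{\tr_{k,i}}C_i\xrightarrow{\tr_{i,0}}C_0\rightarrow\bar C_0.$$
By $C_i$-linearity, the restriction of $\psi$ to $C_i$ factors through multiplication by $\tr_{k,i}(u)$. So $V\wedge\psi$ is null on $V\wedge C_i$, and it extends over $V\wedge(C_k/C_i)\simeq V\wedge(\bar C_k/\bar C_i)$. We obtain a map
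$$z:V\wedge\bar C_k\rightarrow V\wedge\bar C_0$$
which is null on $V\wedge\bar C_i$, and whose composite with the projection from $V\wedge C_k$ is $V\wedge\psi$. We will show that $z$ is an equivalence, which contradicts Lemma \ref{ess}.

We have $E_0C_k=\Lambda_0$ and $E_{-1}C_k=\Lambda_k/(\gamma-1)$, and the trace identifies the latter with $\Lambda_0$. Thus $E_*\bar C_k$ is the odd part of $E_*C_k$, and it is free. So after $K(n)$-localization the projection $E\wedge C_k\rightarrow E\wedge\bar C_k$ has an $E$-linear section $s$, and
$$E\wedge z\simeq V\wedge((E\wedge\psi)\circ s).$$
By Lemma \ref{trace}, the image of $u$ in $\Lambda_0$ is the integer $u_0=1-\sum a_jp^{j-k}$, which is a unit. By the same lemma, $(E\wedge\psi)\circ s$ induces the isomorphism
$$u_0\Tr:\Lambda_k/(\gamma-1)\rightarrow\Lambda_0$$
in odd degrees. Hence the cofiber of $z$ has trivial $E$-homology. It is dualizable, so it is zero.
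\end{proof}

Now we express these classes as cardinalities over a finite complex.

\begin{thm}\label{card}
There are a finite complex $Y$ and maps $f_k:Z_k\rightarrow Y$ for $k\geq i$, with fibers $K(\Z/qp^k,n-1)$, such that for every $K\geq i$ the classes $|f_i|,\dots,|f_K|$ generate a subgroup of $T^0(Y)$ of order at least $p^{K-i+1}$. If $n=2$, these classes have denominator at most $\mu^{K+2}$, where $\mu$ does not depend on $K$.
\end{thm}
\begin{proof}
Let $o_k:B\Z\rightarrow(B_k)_{h\Z}$ be the zero section, and let $f_k$ be its homotopy pullback to $B=(B_i)_{h\Z}$. The norm identifies $\one[B_k]^{h\Z}$ with the cochains on $(B_k)_{h\Z}$, and it takes $1$ to $|o_k|$. So it takes $\iota^!(1)\in\pi_0\one[B_i]^{h\Z}$ to $|f_k|$. Therefore the homomorphism
$$T^0(B)\cong\pi_0(V\wedge\one[B_i]^{h\Z})\rightarrow\pi_0(V\wedge C_i)$$
sends $|f_k|$ to $\delta_k$.

The spectrum $\one[B]$ is the cofiber of $\gamma-1$ on $\one[B_i]$, so $DV\wedge\one[B]$ is compact. Hence $DV\wedge\one[Y]\rightarrow DV\wedge\one[B]$ has a section for some finite subcomplex $Y$ of $B$. Then $T^0(B)\rightarrow T^0(Y)$ is injective, and we restrict the $f_k$ to $Y$. By Lemma \ref{indep}, the chain of $p$-groups
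$$0\subset\langle|f_K|\rangle\subset\langle|f_{K-1}|,|f_K|\rangle\subset\dots\subset\langle|f_i|,\dots,|f_K|\rangle$$
in $T^0(Y)$ is strictly increasing. This gives the first statement.

For $n=2$, the subgroups of $\Z/qp^k$ factor $o_k$ through the spaces $K(\Z/p^s,2)_{h\Z}$. This makes $o_k$, and hence $f_k$, a composite of at most $k+2$ fibrations with fibers $B\Z/p$. Corollary \ref{tow} gives the second statement.
\end{proof}

\section{Determination of an Euler characteristic}\label{eul}

We now show that $\Phi_nX$ is dualizable and nonzero for the spaces of Theorem \ref{main}. At height two, the $E$-homology for odd spheres was computed by Zhu \cite{zhu}, following Behrens and Rezk \cite{br20} and Wang \cite{wa15}. We need much less, and a determinant suffices at all heights.

Let $\mathcal{O}$ be the localization of $E_0$ at the prime ideal $(p)$. It is a discrete valuation ring, and we write $\nu$ for its valuation. Call a $T(n)$-local spectrum $Q$ \emph{admissible} if it is dualizable and $E^0Q\otimes\mathcal{O}$ and $E^1Q\otimes\mathcal{O}$ have finite length. In that case put
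$$\chi(Q)=\length(E^1Q\otimes\mathcal{O})-\length(E^0Q\otimes\mathcal{O}).$$
If two terms of a cofiber sequence are admissible then so is the third, and $\chi$ is additive.

\begin{lem}\label{layer}
Let $d$ be odd and $1\leq k\leq n$. The $T(n)$-local cofiber of $L(k)_d\rightarrow L(k)_{d+2}$ is admissible, with
$$\chi=p^{\binom k2}\binom{n-1}{k-1}_p.$$
\end{lem}
\begin{proof}
Let $A=(\Z/p)^k$. The spectrum $\Sigma^\infty(S^{d\sigma_A})_{hA}$ is built from finitely many classifying spaces of subgroups of $A$, so $L(k)_d$ is $T(n)$-locally dualizable.

The representation $2\sigma_A=\mathbb{C}\otimes\sigma_A$ of $A\rtimes GL(A)$ is complex. The Thom isomorphism therefore identifies $E^*L(k)_{d+2}\rightarrow E^*L(k)_d$ with the endomorphism of $E^*L(k)_d$ given by the Euler class $e$ of $\mathbb{C}\otimes\sigma_A$. This class is the product of the Euler classes of the nontrivial characters of $A$. For an endomorphism of a finitely generated $\mathcal{O}$-module which is invertible over the fraction field, the length of the cokernel minus the length of the kernel is the valuation of the determinant. So we may compute over an algebraic closure $\mathbb{K}$ of the fraction field.

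By \cite[Theorem C]{hkr}, there is a $GL(A)$-equivariant isomorphism of $\Z/2$-graded vector spaces
$$\mathbb{K}\otimes\tilde E^*((S^{d\sigma_A})_{hA})\cong\prod_{\alpha:\Z_p^n\rightarrow A}\tilde H^*((S^{d\sigma_A})^{\operatorname{im}\alpha};\mathbb{K})^A.$$
The rank of the Steinberg idempotent on a representation over $\mathbb{K}$ is the multiplicity of the irreducible representation $\St_A$, which has dimension $p^{\binom k2}$.

First suppose that $A'=\operatorname{im}\alpha$ is a proper subgroup, and put $A''=A/A'$. The fixed sphere is $S^{d\sigma_{A''}}$. Since $d$ is odd, a permutation of $A''$ acts on its reduced cohomology by the sign. The stabilizer of $\alpha$ is $\operatorname{Hom}(A'',A')\rtimes GL(A'')$, and the invariants of $\operatorname{Hom}(A'',A')$ in $\St_A$ are $\St_{A'}\otimes\St_{A''}$. So the orbit of $\alpha$ can contribute only if $\St_{A''}$ is the sign character. This forces $A''=\Z/p$, where $\St_{A''}$ is trivial. For odd $p$, a generator of $\mathbb{F}_p^\times$ is an odd permutation of $A''$, so there is no contribution. For $p=2$, the nontrivial translation of $A''$ is odd, so the $A$-invariants already vanish.

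Hence only the surjective $\alpha$ contribute, and they do so in even degree. They correspond to the embeddings of the character group of $A$ into the group $\mathbb{G}[p]\cong(\Z/p)^n$ of roots of the $p$-series in $\mathbb{K}$. The group $GL(A)$ permutes them freely, with one orbit for each subgroup $H\subset\mathbb{G}[p]$ of order $p^k$. Such an orbit contributes a space of dimension $p^{\binom k2}$, on which $e$ acts by the product of the nonzero roots lying in $H$. In particular $e$ is invertible over $\mathbb{K}$.

Every nonzero root lies in $\binom{n-1}{k-1}_p$ of the subgroups $H$. By the Weierstrass preparation theorem, the product of all the nonzero roots is $p$ times a unit of $E_0$. So $\nu(\det e)=p^{\binom k2}\binom{n-1}{k-1}_p$, and the lemma follows from the long exact sequence.
\end{proof}

Put $\kappa=\prod_{j=1}^{n-1}(1-p^j)$, which is not zero.

\begin{thm}\label{chi}
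For $d\geq1$, the spectrum $\Phi_nS^d$ is admissible and $\chi(\Phi_nS^d)=\kappa\lfloor d/2\rfloor$.
\end{thm}
\begin{proof}
We have $\Phi_nS^1=0$. For odd $d$, Section \ref{bk} and Lemma \ref{layer} show that the cofiber of $\Sigma^{-d}\Phi_nS^d\rightarrow\Sigma^{-d-2}\Phi_nS^{d+2}$ is admissible. By the Gaussian binomial theorem its Euler characteristic is
$$\sum_{k=1}^n(-1)^kp^{\binom k2}\binom{n-1}{k-1}_p=-\sum_{j=0}^{n-1}p^{\binom j2}\binom{n-1}{j}_p(-p)^j=-\kappa.$$
An odd suspension changes the sign of $\chi$, so the odd case follows by induction. For $d=2m$, the James fibration $S^{2m-1}\rightarrow\Omega S^{2m}\rightarrow\Omega S^{4m-1}$ gives admissibility, and
$$\chi(\Phi_nS^{2m})=\kappa(2m-1)-\kappa(m-1)=\kappa m.\qedhere$$
\end{proof}

\begin{cor}\label{nz}
For $X$ as in Theorem \ref{main}, the spectrum $\Phi_nX$ is dualizable and nonzero.
\end{cor}
\begin{proof}
Only $G/H$ remains. The standard fibrations over spheres show that $\Phi_n$ of $SU(m)$, $Sp(m)$ and $SO(m)$ is admissible, with $\chi/\kappa$ equal to $\binom m2$, $m^2$ and $\lfloor(m-1)^2/4\rfloor$ respectively. In each case this is the number of positive roots. Finite covers and tori do not affect $\Phi_n$, so the same description holds for $G$ and $H$. Hence $\Phi_n(G/H)$ is admissible with $\chi\neq0$.
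\end{proof}

\section{Passage to the actual homotopy groups}\label{act}

Let $X$ be as in Theorem \ref{main}. Up to now $W$ was arbitrary, and we now choose it to suit $X$.

\begin{lem}\label{choice}
There are finite spectra $W$ and $U_1$ of type $n$ with $L_{T(n)}W\simeq\Phi_nX\wedge U_1$.
\end{lem}
\begin{proof}
Take any $U_0$ of type $n$. By Corollary \ref{nz}, $Q=\Phi_nX\wedge U_0$ is compact and nonzero. So it is the image of an idempotent $e$ on the telescope $L_{T(n)}W_0$ of a finite spectrum $W_0$ of type $n$. The restriction of $1-e$ to $W_0$ factors through a finite stage of this telescope. Let $W$ be the cofiber of the resulting map of finite spectra. Then $L_{T(n)}W$ is the cofiber of $1-e$, which is $Q\vee\Sigma Q$. As this is nonzero, $W$ has type $n$. Take $U_1=U_0\vee\Sigma U_0$.
\end{proof}

We apply Theorem \ref{card} to this $W$, and put $F=V\wedge DY_+$. Then $T^0(Y)=\pi_0L_{T(n)}F$. Up to the periodicity isomorphism $v^M$, the classes of denominator at most $M$ form the image of
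$$\pi_{M|v|}F\rightarrow\pi_{M|v|}L_{T(n)}F.$$
Let $U$ be a finite complex whose suspension spectrum is $\Sigma^aDU_1\wedge W\wedge Y_+$, with $a$ large. It has type $n$, and Lemma \ref{choice} gives
\begin{equation}\label{cmp}
\Sigma^{-a}L_{T(n)}F\simeq\Phi_nX\wedge DU.
\end{equation}

\begin{proof}[Proof of Theorem \ref{per}]
By Theorem \ref{card} and (\ref{cmp}), the group $v_n^{-1}\pi_{-a}(X;U)$ is infinite. The finite spectra $U'$ of type at least $n$ for which every homotopy group of $\Phi_nX\wedge DU'$ is finite form a thick subcategory. It does not contain $U$, so by \cite{hs98} it contains no spectrum of type $n$.

If $\Phi_nX$ were $K(n)$-local, then so would be $L_{T(n)}W$ by Lemma \ref{choice}. This is the telescope conjecture at height $n$, which is false by \cite{bhls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=2$. Let $t$ be the degree of a $v_2$-self map of $U$, and put $\cM=\Map_*(U,X)$. The spectrum $F$ is finite. By (\ref{cmp}) and Section \ref{bk}, the localization map $F\rightarrow L_{T(2)}F$ is therefore represented, for all large $s$, by maps of spaces
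$$\Sigma^{st-a}F\rightarrow\cM.$$
Here the sources are the suspensions of one fixed finite complex. By the Freudenthal theorem, there is a constant $c_0$ such that, whenever $j\geq0$ and $st\geq j+c_0$, this map is defined and every element of $\pi_jF$ is represented in the unstable group $\pi_{j+st-a}(\Sigma^{st-a}F)$. For such $j$ and $s$, the image of
$$\pi_{j+st-a}\cM\rightarrow\pi_jL_{T(2)}F$$
contains the image of $\pi_jF$.

Let $N$ be large. Let $K$ be the largest integer with $2\mu^{K+2}|v|+c_0\leq N$, and put $j=\mu^{K+2}|v|$. Choose $s$ so that $h=j+st-a$ lies in the interval $[N,N+t)$. Then $st\geq N-j\geq j+c_0$. By Theorem \ref{card}, the order of $\pi_h\cM$ satisfies
\begin{equation}\label{low}
\log_p\#\pi_h\cM\geq K-i+1\geq\frac{\log N}{\log\mu}-O(1).
\end{equation}

It remains to remove the coefficients. A nonzero finite spectrum whose total homology is a finite $p$-group has an element of order $p$ in its lowest homotopy group. This gives a map from a mod $p$ Moore spectrum whose cofiber has smaller homology. So for $a$ large, $U$ is built by finitely many cofiber sequences from Moore spaces $S^{m_\beta}\cup_pe^{m_\beta+1}$. The higher homotopy groups of $X$ are finitely generated, so the kernel of $p$ on each has dimension at most its $p$-rank. The long exact sequences give
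$$\log_p\#\pi_h\cM\leq\sum_\beta\bigl(\rk_p\pi_{h+m_\beta}(X)+\rk_p\pi_{h+m_\beta+1}(X)\bigr).$$
The finite list of numbers $m_\beta$ does not depend on $N$. Together with (\ref{low}), this proves the theorem with $\ell=t+\max m_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}]
If $\pi_*(X)\otimes\mathbb{Q}$ is infinite dimensional, then $\sum_{j\leq N}\dim\pi_j(X)\otimes\mathbb{Q}$ grows exponentially \cite[Section 33]{fht}, and the bound holds at every prime.

Otherwise, by McGibbon and Wilkerson \cite{mw86}, for all but finitely many $p$ the space $\Omega X$ is $p$-locally a finite product of odd spheres and of spaces $\Omega S^d$ with $d\geq3$ odd. There is at least one factor of the second kind. Indeed, if there were none, the rational homotopy of $X$ would be nonzero and even, and $H^*(X;\mathbb{Q})$ would be an infinite dimensional polynomial algebra. So $\rk_p\pi_j(X)\geq\rk_p\pi_j(S^d)$ for all $j$. Summing the inequality of Theorem \ref{main} over disjoint intervals gives the result.
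\end{proof}

\begin{rem}
This section used only that $\Phi_nX$ is dualizable and nonzero, and that the higher homotopy groups of $X$ are finitely generated. So the bound of Theorem \ref{main} also holds for $X=\Omega^\infty\Sigma^\infty S^0$, which gives a rate for the statement on stable stems announced in \cite{bhls}.
\end{rem}

\begin{rem}
We do not determine which degrees in the interval $[N,N+\ell]$ carry the large groups, and we do not treat rationally acyclic complexes. There also remains a wide gap between the logarithm and the upper bound of Burklund and Senger.
\end{rem}

\end{document}
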